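\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem*{TA}{\sc theorem A}
\newtheorem*{TB}{\sc theorem B}
\newtheorem*{TC}{\sc theorem C}
\newtheorem*{TD}{\sc theorem D}
\newtheorem{thm}{\sc theorem}[section]
\newtheorem{pro}[thm]{\sc proposition}
\newtheorem{lem}[thm]{\sc lemma}
\newtheorem{cor}[thm]{\sc corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{\sc definition}
\newtheorem{ntt}[thm]{\sc notation}
\newtheorem{qst}[thm]{\sc question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{\sc remark}

\newcommand{\F}{{\mathcal F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{{\bf S}}
\newcommand{\D}{{\bf D}}
\newcommand{\T}{{\bf T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\st}{{\rm st}}

\begin{document}

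\title[Conformal symplectic foliations on closed manifolds]
{Leafwise conformal symplectic structures and contact deformations on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove an existence h-principle for leafwise conformal symplectic structures on closed manifolds with a taut codimension-$1$ foliation, when the Lee form is expanding along every leaf. For leaves of dimension at least $6$, Stokes' formula is then the only obstruction to an exact structure. It follows that, in all odd dimensions from $5$ on, taut almost symplectic foliations with expanding holonomy deform linearly to contact structures. In dimension $5$, linear holonomy alone is not enough. We also answer in the negative a tightness question of Bertelson and Meigniez.
\end{abstract}
\maketitle

\section{introduction}

Eliashberg and Murphy \cite{EM} built conformal symplectic structures on all closed almost symplectic manifolds with nonzero first Betti number. Bertelson and Meigniez \cite{BM} showed that the Lee class may be any nonzero class. They also built such structures along the leaves of taut codimension-$1$ foliations, provided that every leaf reaches a concave boundary. The present paper does without the boundary: the overtwisted contact structures which enter the leaves through it in \cite{BM} are here brought in from infinity.

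\subsection{Existence of leafwise conformal symplectic structures}

Consider a closed manifold, a taut codimension-$1$ foliation with leaves of dimension $2n\ge4$, and a leafwise closed $1$-form $\eta$. Call $\eta$ \emph{expanding} if its integrals over the leafwise paths issued from any given point are unbounded above.

Theorem $A$ in Section \ref{existence_sec} is an existence h-principle for such Lee forms. For $n\ge3$ it is a complete answer: a nondegenerate leafwise $2$-form is homotopic to one of the form $d\lambda-\eta\wedge\lambda$ if and only if no transverse measure has Radon-Nikodym cocycle $\exp(-n\int\eta)$. For every $n\ge2$, the homotopy exists if each minimal set contains a loop of negative period whose holonomy repels on neither side. The case of a product foliation gives back Theorem $A$ of \cite{BM} in dimensions at least $4$, and extends it to loops of structures.

\subsection{Filling overtwisted foliations}

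Theorem $B$, also in Section \ref{existence_sec}, allows a boundary which is entirely convex, and makes its leaves overtwisted. Thus the concave boundary in Theorem $B$ of \cite{BM} is unnecessary when $\eta$ is expanding. Bertelson and Meigniez asked whether such a convex boundary must be tight when $\eta$ is the holonomy form (\cite{BM}, Question 6.6). The answer is no, in every dimension.

\subsection{Deforming foliations to contact structures}

In dimension $3$, a foliation deforms linearly to contact structures when each of its minimal sets has linear holonomy \cite{ET}. Bertelson and Meigniez proved a higher-dimensional version for manifolds whose boundary meets every leaf, and left the closed case open. Gironella and Toussaint \cite{GT} obtained conformal symplectic foliations in every almost contact class in dimensions at least $7$, and on simply connected almost contact $5$-manifolds. Their general construction creates compact leaves which obstruct these deformations; they give deformable examples on certain round connected sums. See \cite{CG,GY} for related rigidity results.

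Theorem $C$ in Section \ref{deformation_sec} linearly deforms every taut, leafwise almost symplectic foliation with expanding holonomy on a closed manifold of dimension at least $5$. Every almost contact class contains such a foliation, with dense leaves. Theorem $D$ shows that, in dimension $5$, ``expanding'' cannot be weakened to the $3$-dimensional hypothesis. We do not know if it can in higher dimensions.

\medskip
The proofs start from the method of \cite{BM}, which treats a leafwise Morse function away from its leafwise local extrema. We replace the minima by a recurrent flow, somewhat like a solenoid, which spends most of its time along paths where $\int\eta$ is very negative. Two points are new. First, an overtwisted ball contains arbitrarily many disjoint copies of itself, with a conformal factor bounded above independently of their number. Second, a \emph{valve} lets the flow switch from one family of paths to another at a bounded cost. The maxima are treated by a Ponzi scheme in the sense of \cite{BW}.

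\begin{ntt}
Foliations are smooth, cooriented, and transverse to the boundary. Forms, vector fields, paths and isotopies are leafwise unless otherwise stated. Contact structures are cooriented. We write $\D^d$, $\Sp^{d-1}$, $\T^d$ for the ball, the sphere and the torus. The statements of \cite{BM} are numbered as in its first arXiv version.
\end{ntt}

\section{Elements of conformal symplectic geometry}\label{elements_sec}

Let $\F$ be a codimension-$1$ foliation on a compact manifold $M$, with oriented leaves of dimension $2n\ge4$. Let $\eta$ be a closed $1$-form and $d_\eta=d-\eta\wedge\cdot$. A $1$-form $\lambda$ is \emph{$\eta$-Liouville} if $(d_\eta\lambda)^n>0$. Since $d_{\eta+dF}(e^F\lambda)=e^Fd_\eta\lambda$, we are free to add an exact form to $\eta$. In particular, we can make $\eta$ vanish on a domain $\Sp^1\times\D^{2n}$ foliated by its slices.

Fix a leafwise volume form $\nu$. Any $1$-form $\lambda$ determines a function $c$ and a vector field $X$ by
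$$(d_\eta\lambda)^n=c\,\nu,\qquad \iota_X\nu=n\,\lambda\wedge(d\lambda)^{n-1}.$$
Where $X\neq0$, the kernel of $\lambda$ is an even contact structure, with characteristic direction $X$. Where $c>0$, the Liouville field is $X/c$. For every $1$-form $\theta$ one has
\begin{equation}\label{basic_eqn}
(d_\eta\lambda+\theta\wedge\lambda)^n=(c+\theta(X))\,\nu,\qquad \LL_X\lambda=(c+\eta(X))\,\lambda .
\end{equation}
Suppose that $c>0$ at the zeros of $X$. Then the forms $\theta$ with $c+\theta(X)>0$ make a nonempty convex set. We say that the corresponding forms $d_\eta\lambda+\theta\wedge\lambda$, and their positive multiples, are \emph{adapted} to $\lambda$. Their homotopy class among nondegenerate $2$-forms is the \emph{formal class} of $\lambda$. It does not change when $\lambda$ is multiplied by a positive function.

\begin{dfn}
The \emph{gain} of an orbit segment of $X$ is the integral of $c$ along it. The form $\lambda$ is \emph{Liouville on average} on a compact domain if there are $\eps,\Lambda>0$ such that every orbit segment in this domain, of duration $T$, has gain at least $\eps T-\Lambda$.
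\end{dfn}

This property implies that $c>0$ at the zeros of $X$. It is invariant under rescaling, since multiplying $\lambda$ by $e^g$ adds to the gain the variation of $g$. The next lemma is a classical averaging argument (compare \cite{Su}).

\begin{lem}\label{average_lem}
Assume that $\lambda$ is Liouville on average on $M$, and that $X$ exits through $\partial M$. Then $e^g\lambda$ is $\eta$-Liouville for some function $g$.
\end{lem}

\begin{proof}
Attach $\partial M\times[0,\infty)$ to $M$. Extend $X$ transversely to the slices, and extend $c$, so that $X=\partial_t$ and $c=1$ for $t\ge1$. The inequality on the gains persists, with other constants. Let $\phi^t$ be the flow, take $T>\Lambda/\eps$, and put
$$g=\frac1T\int_0^T(T-t)\,c\circ\phi^t\,dt .$$
Then $c+X\cdot g=\frac1T\int_0^Tc\circ\phi^t\,dt>0$. Apply (\ref{basic_eqn}) with $\theta=dg$.
\end{proof}

Let an orbit segment $\gamma$ join two hypersurfaces transverse to $X$, and choose \emph{reference forms} $\beta$, $\beta'$ for the contact structures induced on them. The holonomy $h$ of the flow along $\gamma$ is a contact map. We call
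\begin{equation}\label{gain_eqn}
\log(h^*\beta'/\beta)-\int_\gamma\eta
\end{equation}
the \emph{relative gain} of $\gamma$. It is additive, and depends on $\lambda$ only through its kernel. By (\ref{basic_eqn}), it equals the gain when $\beta$ and $\beta'$ are the restrictions of $\lambda$. Hence the relative gains across a domain on which $\lambda$ is Liouville on average are bounded below.

\begin{lem}\label{return_lem}
Let $C$ be a finite union of compact domains, on each of which $\lambda$ is Liouville on average. Let $D\subset C$ be a compact hypersurface transverse to $X$, with a reference form. Assume that any orbit segment in $C$ whose interior avoids $D$ splits into a bounded number of segments, each inside one domain. If every first return from $D$ to $D$ has relative gain at least $1$, then $\lambda$ is Liouville on average on $C$.
\end{lem}

\begin{proof}
Rescale $\lambda$ so that it restricts to the reference form. Segments whose interior avoids $D$ have gain at least $\eps T-\Lambda$, for some $\eps,\Lambda>0$. So first returns have gain at least $\max(1,\eps T-\Lambda)\ge\eps T/(\Lambda+1)$. Any segment consists of first returns and of at most two other such segments.
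\end{proof}

\begin{rmk}\label{insertion_rmk}
Let $Y\times[0,1]$ be a flow box of $X$. Let $\psi_t$ be a contact isotopy compactly supported in $\Int Y$, with $\psi_0={\rm id}$, and stationary near $t=0,1$. Push $\ker\lambda$ forward by $(y,t)\mapsto(\psi_t(y),t)$. The new even contact structure agrees with the old one near the boundary of the box, and its characteristics are the curves $t\mapsto(\psi_t(y),t)$. Choose a defining form equal to $\lambda$ near the boundary. We call this \emph{inserting} $\psi_t$. The formal class is unchanged, since the isotopy can be turned on gradually.
\end{rmk}

A \emph{transport} $(h,\kappa)$ is given by a continuous family of paths $\gamma_s$, joining the points $s$ of a transverse interval to the points $h(s)$ of another one, $h$ being a diffeomorphism; here $\kappa(s)=\int_{\gamma_s}\eta$.

\begin{dfn}\label{expanding_dfn}
(i) The form $\eta$ is \emph{expanding} if, for every $x\in M$, the integrals of $\eta$ over the paths issued from $x$ are unbounded above.

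(ii) A loop $\gamma$ is \emph{absorbing} if $\int_\gamma\eta<0$ and if its holonomy maps into themselves some arbitrarily small compact intervals containing the base point in their interior.

(iii) An \emph{$\eta$-conformal measure} is a nonzero positive Radon measure $\mu$ on the transversals such that $h^*\mu=e^{-n\kappa}\mu$ for every transport.
\end{dfn}

By compactness, $\eta$ is expanding as soon as every point is the origin of a path with $\int\eta>0$.

\begin{lem}\label{stokes_lem}
If $M$ is closed and has an $\eta$-conformal measure, then it has no $\eta$-Liouville form.
\end{lem}

\begin{proof}
In a foliated chart, write $\eta=dF$ with $F=0$ on a transversal. Integrate a $2n$-form $\Theta$ supported in the chart by taking $\int e^{-nF}\Theta$ on each plaque, and then integrating against $\mu$. By conformality this defines a global functional. It is positive on volume forms, and vanishes on $d_{n\eta}$-exact forms by Stokes' formula. But $(d_\eta\lambda)^n=d_{n\eta}(\lambda\wedge(d_\eta\lambda)^{n-1})$.
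\end{proof}

\section{Tools from overtwisted contact geometry}\label{tools_sec}

Fix an overtwisted compact contact ball $B$ of dimension $2n-1$, with a contact form $\beta_B$. We use three known results.

\medskip
{\bf (BEM)} (\cite{BEM}, Theorems 1.5 and 1.6, Corollary 1.4.) Consider a foliation with leaves of dimension $2n-1$ on a compact manifold $V$, and a closed set $A\supset\partial V$. An \emph{overtwisted basis} is a finite family of disjoint embeddings $T_i\times B\to V\setminus A$, contact on each slice, which together meet all the leaves of $V\setminus A$. A leafwise contact structure is called \emph{overtwisted} here if it has such a basis. Relative to $A$ and to a basis, the inclusion of the leafwise contact structures into the leafwise almost contact structures is a weak homotopy equivalence. In particular, an almost contact structure which is genuine near $A$ is homotopic relative to $A$ to an overtwisted one, provided that the leaves confined to the neighborhood of $A$ already carry a basis. Finally, every compact contact ball embeds in every overtwisted manifold of its dimension.

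\smallskip
{\bf (EM)} (\cite{EM}, Theorem 1.1, and its sutured form as used in \cite{BM}, Section 3.) (a) Let $H_i$ be the standard Morse block around a critical point of index $1\le i\le 2n-1$ in dimension $2n$. It is bounded by two pieces of level sets and by gradient lines. Then $H_i$ has a Liouville form whose Liouville field is a positive multiple of the gradient near $\partial H_i$. (b) For $n\ge3$, there is a Liouville cobordism $\Sp^{2n-1}\times[0,1]$ from an overtwisted sphere to the standard sphere.

\smallskip
{\bf (CMP)} (\cite{CMP}.) If $\beta$ is an overtwisted contact form, then so is $\beta+x\,dy-y\,dx$ on the product with a large enough disk.

\medskip
We shall often use that $SO(2n)/U(n)=SO(2n-1)/U(n-1)$ is connected and simply connected.

\subsection{Packing and moving contact balls}

The map in the next proof is a rescaling of an invariant neighborhood of a convex surface \cite{Gi}. What matters is the upper bound on its conformal factor.

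\begin{lem}\label{packing_lem}
There is a constant $K$ with the following property. For every $k$, there are contact embeddings $\sigma_1,\dots,\sigma_k:B\to\Int B$, with disjoint images, such that
$$(Kk)^{-1}\le\sigma_i^*\beta_B/\beta_B\le K.$$
\end{lem}

\begin{proof}
Let $P$ be the product of the cylinder $\{r^2\le2\pi,\ 0\le z\le1\}\subset\R^3$ with $n-2$ large disks, with coordinates $w=(x_j,y_j)$ on the disks. Endow it with
$$\beta=\cos(r^2)\,dz+\sin(r^2)\,d\theta+\sum_j(x_jdy_j-y_jdx_j).$$
By (CMP), $P$ is overtwisted. By (BEM), each of $B$ and $P$ embeds in the interior of the other. So it is enough to prove the statement for $P$.

Let $\vartheta(t)$ be the continuous argument of $(2k\cos t,\sin t)$ with $\vartheta(0)=0$. It is a diffeomorphism of $[0,2\pi]$, and
$$(\cos\vartheta,\sin\vartheta)=g\cdot(2k\cos t,\sin t),\qquad g(t)=(4k^2\cos^2t+\sin^2t)^{-1/2}.$$
Note that $1/2k\le g\le1$. The maps
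$$(r,\theta,z,w)\mapsto\Big(\sqrt{\vartheta(r^2)},\ \theta,\ \frac{z+2i-2}{2k},\ \sqrt{g(r^2)}\,w\Big),\qquad 1\le i\le k,$$
are embeddings of $P$ into itself with disjoint images. They pull $\beta$ back to $g(r^2)\beta$.
\end{proof}

\begin{lem}\label{moving_lem}
Let $Y$ be a compact manifold with a codimension-$1$ foliation and a leafwise contact structure $\xi$, the leaves having dimension $2n-1$. Let $O\subset\Int Y$ be an overtwisted basis, made of tubes $\Sp^1\times B$. Let $I$ be a finite disjoint union of compact intervals, $\Delta$ a compact contact ball with center $o$, and
$$\chi_0,\chi_1:I\times\Delta\to\Int Y\setminus O$$
two embeddings which send each slice into a leaf by a contact map. Let $\gamma_s$ be a continuous family of paths from $\chi_0(s,o)$ to $\chi_1(s,o)$.

Then there is a contact isotopy $\psi_t$, compactly supported in $\Int Y$, such that $\psi_1\chi_0=\chi_1$ and that the path $\psi_t\chi_0(s,o)$ is homotopic to $\gamma_s$.
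\end{lem}

\begin{proof}
A collision of two points is a condition of codimension $2n\ge4$, and the triples $(s,s',t)$ have dimension $3$. So after a generic leafwise perturbation, the maps $s\mapsto\gamma_s(t)$ are embeddings, and avoid the core of $O$. Push them off $O$. By isotopy extension and by the uniqueness of tubular neighborhoods, there is a smooth isotopy $\Phi_t$, fixed near $O\cup\partial Y$, which follows the $\gamma_s$ and satisfies $\Phi_1\chi_0=\chi_1$ near $I\times\Delta$.

Put $A=\chi_0(I\times\Delta)$ and $\xi_t=\Phi_t^*\xi$. Near $A$, the path $\xi_t$ is a loop. This loop is contractible among almost contact structures, the components of $A$ being contractible. So $\xi_t$ is homotopic, with fixed ends, to a path of almost contact structures which is constant near $A$. By (BEM) relative to $A$, we can take this path $\xi'_t$ to consist of contact structures. By (BEM) again, we can take the homotopy to consist of contact structures. All this is relative to $O\cup\partial Y$.

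Gray's theorem now deforms $\Phi_t$, with fixed ends, into an isotopy $\Phi'_t$ with $\Phi_t'^*\xi=\xi'_t$. It also gives an isotopy $\Theta_t$, fixed near $A$, with $\Theta_t^*\xi'_t=\xi$. Take $\psi_t=\Phi'_t\Theta_t$.
\end{proof}

\subsection{Cobordisms without extrema}

\begin{dfn}
A \emph{piece} is a compact foliated manifold with corners $W$, with boundary $\partial_-W\cup\partial_0W\cup\partial_+W$, together with a leafwise Morse function $f:W\to[0,1]$, such that:
\begin{itemize}
\item $\partial_-W=f^{-1}(0)$ and $\partial_+W=f^{-1}(1)$;
\item the \emph{lateral face} $\partial_0W$ is empty or is a product with $[0,1]$, on which $f$ is the projection;
\item the critical circles are interior, have indices between $1$ and $2n-1$, and have orientable descending manifolds.
\end{itemize}
\end{dfn}

The next statement is a relative form of Theorem $B$ of \cite{BM}, and the proof is the one given there.

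\begin{pro}\label{extension_pro}
Let $W$ be a piece and $\omega$ a nondegenerate $2$-form on $W$. Near $\partial W$, let $\lambda$ be a $1$-form to which $\omega$ is adapted. Assume that $X\cdot f>0$, that $X$ is tangent to $\partial_0W$, and that $\lambda$ is overtwisted on $\partial_\pm W$.

Then $\lambda$ extends to a form which is Liouville on average on $W$, in the formal class of $\omega$ relative to $\partial W$.
\end{pro}

\begin{proof}
Each critical circle has a neighborhood $\Sp^1\times H_i$, foliated by its slices, on which $f$ is a function of the first factor plus a fixed quadratic form. Let $H$ be the union of these blocks, and assume that $\eta=0$ near $H$. Put on every slice the form given by (EM)(a), and homotope $\omega$ to its differential there.

On $W'=W\setminus\Int H$, the level sets of $f$ in the leaves form a foliation $\LL$ of codimension $2$. Choose $Z$ with $Z\cdot f>0$, and $Z=X$ near $\partial W'$. The map $\omega\mapsto(\iota_Z\omega,\omega)|_\LL$ is a homotopy equivalence from the nondegenerate forms to the almost contact structures on $\LL$. The structure given by $\omega$ is genuine near $\partial W'$. The only leaves of $\LL$ confined to a thin neighborhood of $\partial W'$ lie close to $\partial_\pm W$, and carry a basis. So, by (BEM), $\lambda$ extends in the class of $\omega$ to a form which is contact on the leaves of $\LL$. This means that $X\cdot f>0$ on $W'$.

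An orbit which crosses a block leaves it at a higher level than it entered. Hence the time spent in $W'$ by an orbit is bounded. Since $c>0$ on the compact set $H$, the conclusion follows.
\end{proof}

We also apply Lemma \ref{moving_lem} and Proposition \ref{extension_pro} to unfoliated manifolds, with $\eta=0$: take the product with a circle and keep one slice.

\begin{lem}[Valve]\label{valve_lem}
There are a $2n$-dimensional piece $E$, which is a ball after rounding the corners, and a family of $1$-forms $\lambda_u$ on $E$, $u\in[0,1]$, such that:
\begin{enumerate}
\item $\lambda_u$ is Liouville on average, with constants independent of $u$;
\item near $\partial E$, the form $\lambda_u$ does not depend on $u$; its flow enters through $\partial_-E$, exits through $\partial_+E$, and is tangent to $\partial_0E$;
\item $\partial_-E$ consists of two copies $B_1$, $B_2$ of $B$, and $\Int\partial_+E$ contains a copy $B_0$ of $B$;
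\item the orbits ending in $B_0$ all start in $B_1$ if $u=0$, and all start in $B_2$ if $u=1$.
\end{enumerate}
There is also a \emph{reversed valve}, with the roles of $\partial_-E$ and $\partial_+E$, and of start and end, exchanged.
\end{lem}

\begin{proof}
Take $k=2$ in Lemma \ref{packing_lem}. Join the two components of $(B_1\sqcup B_2)\times[0,1]$ by a $1$-handle, attached away from the two tubes $\sigma_1(B)\times[0,1]$. Prescribe the product even contact structure on these tubes and near $\partial_-E\cup\partial_0E$. Since $E$ retracts onto this region and an arc, some nondegenerate form on $E$ is adapted to it. By (BEM), extend the contact structure over $\partial_+E$, overtwisted outside the tubes. The complement of the tubes is a piece, whose negative boundary is overtwisted because it contains the balls $\sigma_2(B)$. Apply Proposition \ref{extension_pro} to it.

The top ends of the tubes are two contact embeddings $e_1,e_2:B\to\partial_+E$. Lemma \ref{moving_lem} gives a contact isotopy $\psi_t$ of $\partial_+E$ with $\psi_1e_2=e_1$. Add a flow box on top of $E$, and insert in it the isotopy $(\psi_t)_{0\le t\le u}$, suitably reparametrized. Put $B_0=e_1(B)$. For the reversed valve, use a handle of index $2n-1$.
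\end{proof}

\section{Existence of leafwise conformal symplectic structures}\label{existence_sec}

Recall that $\F$ is \emph{taut} if every leaf meets a closed transversal.

\begin{TA}
Let $\F$ be a taut codimension-$1$ foliation on a closed manifold of dimension $2n+1\ge5$. Let $\eta$ be an expanding closed $1$-form, and $\omega$ a nondegenerate $2$-form, along the leaves.
\begin{enumerate}
\item If $n\ge3$, then $\omega$ is homotopic to $d_\eta\lambda$ for some $\eta$-Liouville form $\lambda$ if and only if there is no $\eta$-conformal measure.
\item For every $n\ge2$, such a form $\lambda$ exists if every minimal set contains an absorbing loop.
\end{enumerate}
When $\lambda$ exists, $\omega$ is homotopic to a nondegenerate $d_\eta$-closed form in any prescribed class of $H^2_\eta(\F)$.
\end{TA}

\begin{cor}
Let $M\to\Sp^1$ be a fibration with closed connected fibres of dimension at least $4$. Let $\eta$ be a fibrewise closed $1$-form, exact on no fibre. Then every fibrewise nondegenerate $2$-form is homotopic to a $d_\eta$-closed one, in any prescribed class.
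\end{cor}

Indeed, each fibre contains loops of both signs of period, with trivial holonomy. For a product, this is Theorem $A$ of \cite{BM}, with a parameter in the circle.

\begin{rmk}
The obstruction in (1) does occur. Suspend the action on the circle of a cocompact Fuchsian group, over a closed almost complex manifold of dimension $2n\ge6$ whose fundamental group maps onto it. Let $\eta_0$ be the holonomy form (Section \ref{deformation_sec}). For $t\ne0$, the form $t\eta_0$ is expanding. A $t\eta_0$-conformal measure is a conformal density of dimension $-nt$, and a cocompact group has one only in dimension $1$. So, for $t\neq0$, there are $t\eta_0$-Liouville forms exactly when $t\neq-1/n$.
\end{rmk}

\begin{TB}
Let $\F$ be a taut codimension-$1$ foliation on a compact manifold $M$ of dimension $2n+1\ge5$, all of whose leaves meet $\partial M$. Let $\eta$ be expanding and $\omega$ nondegenerate.

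Then $\omega$ is homotopic to $d_\eta\lambda$ for some $\eta$-Liouville form $\lambda$ whose Liouville field exits through $\partial M$, and which is overtwisted on every leaf of $\partial M$.
\end{TB}

Orient the leaves by $\omega$. By \cite{FW} and by Propositions 4.3, 4.5 and 4.23 of \cite{BM}, there is a leafwise Morse function $f$ on $M$ whose critical circles have orientable descending manifolds, and such that $|f-{\rm index}|<1/2$ on the critical locus. In Theorem $B$, one can take $f$ constant and maximal on $\partial M$, and without interior leafwise maxima (\cite{BM}, Proposition 4.17). Put
$$V_-=\{f\le3/2\},\qquad V_+=\{f\ge 2n-3/2\}.$$

\begin{pro}\label{cup_pro}
If $\eta$ is expanding, then $V_-$ carries a form which is Liouville on average, lies in the formal class of $\omega$, and is overtwisted on $\partial V_-$, with $X$ exiting through $\partial V_-$.
\end{pro}

\begin{pro}\label{cap_pro}
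Let $M$ be closed. Assume either that every minimal set contains an absorbing loop, or that $n\ge3$ and there is no $\eta$-conformal measure. Then $V_+$ carries a form with the same properties, except that $X$ enters through $\partial V_+$.
\end{pro}

These are proved in Sections \ref{cup_sec} and \ref{cap_sec}.

\begin{proof}[Proof of Theorems $A$ and $B$]
The necessity in (1) is Lemma \ref{stokes_lem}. For the existence, homotope $\omega$ so that it is adapted to the forms given on $V_\pm$. The region between $V_-$ and $V_+$ is a piece, over which Proposition \ref{extension_pro} extends them. An orbit visits each of the three regions at most once, so the resulting form is Liouville on average. Apply Lemma \ref{average_lem}. If $\varpi$ represents a given class in $H^2_\eta(\F)$, then so does $\varpi+t\,d_\eta\lambda$, which for large $t$ is nondegenerate and homotopic to $d_\eta\lambda$.

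In Theorem $B$, the whole of $\{f\ge3/2\}$ is a piece. Use (BEM) to choose an overtwisted structure on $\partial M$ in the class induced by $\omega$, and conclude in the same way.
\end{proof}

\section{Removing the leafwise minima}\label{cup_sec}

In this section we prove Proposition \ref{cup_pro}.

\subsection{The body}\label{body_ssec}

Let $\tau$ be the index-$0$ critical locus. It is a finite union of closed transversals. It meets every minimal set, at a minimum of $f$, and hence meets every leaf. Let $Z$ be an ascending pseudo-gradient, radial in a Morse neighborhood $\tau\times\D^{2n}$ of $\tau$. Fix $v<3/2$ above the critical values of indices $0$ and $1$.

The descending manifolds of the index-$1$ circles meet $\tau\times\Sp^{2n-1}$ along curves. So a generic section of $\tau\times\Sp^{2n-1}\to\tau$ avoids them, and its orbits reach the level $v$. Call \emph{cavity} the union of $\tau\times\D^{2n}$ with a thin tube of orbits around these. The \emph{body} $W_0$ is the closure of the complement of the cavity in $\{f\le v\}$. After lowering $f$ near $\tau\times\Sp^{2n-1}$ to make it constant there, $W_0$ is a piece. Put
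$$D=\partial_-W_0\cong\tau\times B,\qquad Y=\partial_+W_0.$$
Thus $Y$ is the level $v$, minus a tube around a parallel copy of $\tau$.

\begin{lem}\label{path_lem}
A path with endpoints in $Y$ is homotopic in its leaf, with fixed ends, to a path in $Y$.
\end{lem}

\begin{proof}
In a leaf, a point whose orbit misses the level $v$ lies either on the descending manifold of a critical point of index at most $1$, or on the ascending manifold of one of index at least $2$. These are countably many submanifolds of codimension at least $2$. A generic path avoids them and slides to the level $v$ along $Z$. Then push it off the deleted balls.
\end{proof}

The cavity has a neighborhood $N=\tau\times N_0\subset\Int V_-$, where $N_0$ is a ball and $\F$ is the slice foliation. We choose it so that $N\cap W_0$, and the direction of $Z$ near $N\cap\partial W_0$, do not depend on $s\in\tau$. The set $N\cap\partial W_0$ is the product of $\tau$ with a disk. It consists of $D$, of $\partial_0W_0$, and of a collar $\tau\times U$ of $\partial Y$ in $Y$, where $U\cong\Sp^{2n-2}\times[0,1]$. We assume that $\eta=0$ on $N$.

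Near $N\cap\partial W_0$, choose an even contact form independent of $s$, whose characteristic direction is $Z$, and which induces the contact structure of $B$ on the slices of $D$ and an overtwisted structure on $U$. Homotope $\omega$ so that it is adapted to this form, and independent of $s$ on $N$. Extend the contact structure over $Y$ by (BEM). Then extend the form over $W_0$ by Proposition \ref{extension_pro}.

Fix two disjoint copies of $B$ in $\Int U$. Their products with $\tau$ are denoted by $O$ and $O'$. By Lemma \ref{path_lem}, every leaf of $\F$ meets $Y$ in a connected set, so $O$ is an overtwisted basis of $Y$. Fix also a reference form $\beta_Y$, and a flow box $Y\times[0,1]$ which is a collar of $Y$ in $W_0$.

Lemma \ref{path_lem} has a second consequence. Over small enough intervals, a transport $(h,\kappa)$ from $\tau$ to $\tau$ can be realized by paths \emph{in $Y$}, from any point of $s\times U$ to any point of $h(s)\times U$, with the same function $\kappa$.

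\subsection{Closing up the flow}\label{closing_ssec}

Choose two disjoint contact embeddings of $B$ in $U$, away from $O$. Let $D_1,D_2\subset Y$ be the products of their images with $\tau$. Glue $\tau\times E$ to $W_0$, where $E$ is the valve, by identifying
$$\tau\times B_1=D_1,\qquad \tau\times B_2=D_2,\qquad \tau\times B_0=D,$$
and by matching the flows. The even contact structures fit together; we rescale the defining forms near the interfaces. Call $C$ the result.

In each slice we have attached a ball along three disks. So $\tau\times E$ embeds in $N\setminus\Int W_0$ as the product of $\tau$ with a thickened tripod, and $C\subset V_-$. A slice of $\tau\times E$ retracts onto the three disks and a graph. Hence, with $\lambda_0$ on all the slices, the formal class obtained on $C$ is that of $\omega$.

We keep two freedoms, neither of which changes the formal class. We may use $\lambda_{u(s)}$ on $s\times E$, for any smooth $u:\tau\to[0,1]$. We may also insert a contact isotopy in the box $Y\times[0,1]$. Whatever these choices, the relative gain across $W_0$ minus the box, and the relative gain across the valve, are bounded below by a fixed constant.

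\subsection{Choice of the parameters}\label{parameter_ssec}

Let $G$ be a large number. Every point of $M$ is joined to $\tau$ by a path of bounded length. Since $\eta$ is expanding, every $s\in\tau$ therefore has a neighborhood carrying a transport to $\tau$ with $\kappa\ge G$.

Any open cover of $\tau$ is refined by a \emph{two-colored cover}: finitely many compact intervals whose interiors cover $\tau$, colored $1$ or $2$, those of the same color being disjoint. Take such intervals $I_1,\dots,I_k$, with transports $(h_i,\kappa_i)$ realized in $Y$ and satisfying $\kappa_i\ge G$. Choose $u$ so that
\begin{equation}\label{u_eqn}
\{u<1\}\subset\bigcup_{\text{color }1}I_i,\qquad \{u>0\}\subset\bigcup_{\text{color }2}I_i .
\end{equation}
Define the \emph{slots}
$$\chi_0:I_i\times B\to O'=\tau\times B,\qquad (s,b)\mapsto(h_i(s),\sigma_i(b)),$$
where the $\sigma_i$ come from Lemma \ref{packing_lem}. They are disjoint. Let $\chi_1$ be the inclusion of $I_i\times B$ in $D_a$, where $a$ is the color of $I_i$. By Lemma \ref{moving_lem}, there is a contact isotopy of $Y$ which carries $\chi_0$ to $\chi_1$ along the reversed paths of the transports. Insert it in the box.

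Consider a first return from $D$ to $D$. It crosses the body, leaves the box through $D_a$ at some parameter $s$, and crosses the valve to $B_0$. By Lemma \ref{valve_lem} (4) and by (\ref{u_eqn}), $s$ lies in an interval $I_i$ of color $a$. Hence the orbit entered the box through the slot of $I_i$.

The holonomy across the box is thus $\sigma_i^{-1}$. The integral of $\eta$ across the box is $-\kappa_i(s)$, up to the bounded contribution of a vertical segment. On $O'$, the ratio $\beta_Y/\beta_B$ is bounded above and below. By (\ref{gain_eqn}), the relative gain of the whole return is at least
$$\kappa_i(s)-\log K-\Lambda\ \ge\ G-\log K-\Lambda,$$
where $\Lambda$ depends neither on $G$ nor on $k$. For $G$ large this exceeds $1$. By Lemma \ref{return_lem}, the form is Liouville on average on $C$.

\subsection{End of the proof}\label{end_ssec}

The flow exits through $\partial C$, except along the lateral faces. Each of these is a union of orbit segments running from a concave corner to a convex one. Tilt them slightly inwards and round the corners. Then $\partial C$ is smooth and $X$ exits through it. It is overtwisted, with basis $O$.

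Outside $N$, the region $V_-\setminus\Int C$ is a collar. Inside $N$, it is the product of $\tau$ with a connected cobordism, both of whose ends are nonempty. Such a cobordism has a Morse function without local extrema, equal to the collar coordinate near its lateral face. So $V_-\setminus\Int C$ is a piece. Choose an overtwisted structure on $\partial V_-$ by (BEM), and apply Proposition \ref{extension_pro}. This proves Proposition \ref{cup_pro}. \qed

\section{Removing the leafwise maxima}\label{cap_sec}

We now prove Proposition \ref{cap_pro}. Build the body as in Section \ref{body_ssec}, but from $-f$, and keep the notation. Now $\tau$ is the index-$2n$ locus, and the flow enters $W_0$ through $Y$, crosses the box, and exits through $D$. The isotopy in the box will carry the balls glued to $Y$ \emph{onto} the slots. So we need transports with $\kappa$ very negative, and slots whose conformal factor is bounded \emph{below}.

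\subsection{The case of absorbing loops}

Glue the reversed valve as in Section \ref{closing_ssec}. Choose $u$, the slots and the isotopy as in Section \ref{parameter_ssec}, for transports still to be specified. The same computation, with the lower bound of Lemma \ref{packing_lem}, shows that every first return has relative gain at least
\begin{equation}\label{cap_eqn}
-\kappa_i(s)-\log(Kk)-\Lambda .
\end{equation}

An absorbing loop may be based on $\tau$ and realized in $Y$. It gives a compact interval $J\subset\tau$ and a transport $(g,\kappa)$ over $J$, realized in $Y$, with $g(J)\subset J$ and $\max\kappa<0$. Every leaf accumulates on a minimal set, and so meets the interior of such a $J$. Hence there is a two-colored cover $I_1,\dots,I_k$, each interval of which is transported into some $J$. Compose these transports with high powers of the corresponding $g$. The number $k$ does not change, while $\kappa_i\to-\infty$. So (\ref{cap_eqn}) exceeds $1$, and we conclude as in Section \ref{end_ssec}.

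\subsection{The case without conformal measure}

Here $n\ge3$. The lower bound of Lemma \ref{packing_lem} is now too weak. We shall split the flow among many small balls, at the cost of a bounded factor in total volume, and make these balls tight so as to pack them efficiently. Let $\beta_\st$ be the standard contact form on $\R^{2n-1}$.

\begin{lem}\label{reducer_lem}
There is a Liouville manifold with corners $R$, which is a ball after rounding, whose flow enters through a face $\partial_-R$, exits through a face $\partial_+R$, and is tangent to a lateral face. The interior of $\partial_-R$ contains a copy of $B$, and $\partial_+R$ is a compact ball $\Delta\subset(\R^{2n-1},\beta_\st)$.
\end{lem}

\begin{proof}
Take the cobordism of (EM)(b), and a copy of $B$ in its negative end. The Liouville flow expands the volume, so some orbit issued from outside $B$ reaches the positive end. Delete a thin tube of orbits around it. This arc is unknotted, and the standard sphere minus a point is the standard $\R^{2n-1}$.
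\end{proof}

\begin{lem}\label{splitter_lem}
There is a constant $\Lambda$, and for every $m\ge1$ a piece $S_m\cong\T^n\times\D^n$ with a form which is Liouville on average, such that:
\begin{enumerate}
\item the formal class contains a $\T^n$-invariant form;
\item $\partial_+S_m$ consists of $m^n$ copies of $B$, and $\Int\partial_-S_m$ contains a copy of $\Delta$;
\item every orbit from $\Delta$ to $\partial_+S_m$ has gain at least $\log m-\Lambda$ relative to $\beta_\st$ and $\beta_B$.
\end{enumerate}
\end{lem}

\begin{proof}
In the boundary of $S_1=\T^n\times\D^n$, choose an invariant domain $\T^n\times\D^{n-1}$ and a ball disjoint from it. Declare the ball to be $\partial_+S_1$, a collar around it to be $\partial_0S_1$, and the rest to be $\partial_-S_1$. This is a piece for a suitable Morse function. Fix an invariant nondegenerate $2$-form.

Prescribe the structure of $B$ on $\partial_+S_1$, and propagate it along $\partial_0S_1$. On $\T^n\times\D^{n-1}$, prescribe
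$$\beta_0=dq_1+p_2\,dq_2+\dots+p_n\,dq_n .$$
There is no formal obstruction, since invariant almost contact structures with the same orientation are homotopic. Complete the structure on $\partial_-S_1$ by (BEM), and apply Proposition \ref{extension_pro}. The gains relative to $\beta_0$ and $\beta_B$ are bounded below.

Let $S_m$ be the pullback under the covering $(q,p)\mapsto(mq,p)$. This covering pulls $\beta_0$ back to $m\beta_0$, which adds $\log m$ to the gains relative to $\beta_0$ and $\beta_B$. Finally, embed $\Delta$ in $(\T^n\times\D^{n-1},\ker\beta_0)$, independently of $m$.
\end{proof}

The hypothesis enters through a duality argument in the spirit of \cite{Su}.

\begin{lem}\label{load_lem}
For every $\eps>0$, there are finitely many transports $(h_l,\kappa_l)$ between open intervals of $\tau$, and a continuous partition of unity $(\rho_l)$ with compact supports in their domains, such that
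$$\sum_l(\rho_le^{n\kappa_l})\circ h_l^{-1}\le\eps\quad\text{on }\tau .$$
\end{lem}

\begin{proof}
For a continuous $\phi\ge0$ on $\tau$, let $\CC(\phi)$ be the set of the finite sums $\sum(\phi_le^{n\kappa_l})\circ h_l^{-1}$, where $\phi=\sum\phi_l$ and each $\phi_l\ge0$ has compact support in the domain of a transport. This set is convex. Also $\CC(\phi+\phi')=\CC(\phi)+\CC(\phi')$, as one sees by splitting each $\phi_l$ in the proportions of $\phi$ and $\phi'$.

If the lemma fails, the Hahn-Banach theorem gives a probability measure $\mu_0$ on $\tau$ which is at least $\eps$ on $\CC(1)$. Put $\mu(\phi)=\inf_{\CC(\phi)}\mu_0$. This functional is additive and positive, and $\mu(1)\ge\eps$; so it is a nonzero measure. Transports can be composed and reversed, hence $\CC((\phi e^{n\kappa})\circ h^{-1})=\CC(\phi)$. Thus $h^*\mu=e^{-n\kappa}\mu$. Since $\tau$ meets every leaf, $\mu$ extends to an $\eta$-conformal measure, a contradiction.
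\end{proof}

\emph{Closing up the flow ---} In each slice, glue the following pieces one after the other, matching the flows:
\begin{itemize}
\item a copy of $R$, with $D$ glued to the ball $B\subset\partial_-R$;
\item $S_m$, with $\partial_+R$ glued to the ball $\Delta\subset\partial_-S_m$;
\item $m^n$ reversed valves, glued along their balls $B_0$ to the components of $\partial_+S_m$;
\item a copy of $R$ after each of the two exits $B_1$, $B_2$ of each valve.
\end{itemize}
The flow ends on $2m^n$ copies of $\Delta$. Glue them to $Y$ by any disjoint contact embeddings in $U$ away from $O$, and call them the \emph{feet}.

In each slice we have attached $\T^n\times\D^n$ along disks. Embed it in $N_0\setminus\Int W_0$ as a neighborhood of a small Clifford torus, in a ball where $\omega$ is standard, joined to the disks by thin tubes. By Lemma \ref{splitter_lem} (1), the formal class agrees with that of $\omega$ near the torus. The rest retracts onto arcs, so the formal class is that of $\omega$ on the whole of the resulting domain $C$. Its complement in each slice of $N$ is connected.

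Fix a bounded Darboux chart $\Omega\subset U$, away from $O$. Regard $\R^{2n-1}$ as the Heisenberg group, whose left translations preserve $\beta_\st$. Its dilation $\delta_r$ multiplies $\beta_\st$ by $r$ and the volumes by $r^n$. A \emph{cell of size $r$} is a left translate of $\delta_r\Delta$.

Each valve will have its own two-colored cover and its own function $u$ satisfying (\ref{u_eqn}). Over an interval of color $a$, the $a$-th foot of the valve will be carried by a transport $(h,\kappa)$ to a slot
$$(s,x)\mapsto(h(s),\sigma(x))\in\tau\times\Omega,$$
where $\sigma$ maps $\Delta$ onto a cell of some size $r$ by a dilation and a translation. If all the slots are disjoint, Lemma \ref{moving_lem} provides the isotopy to insert. A first return from $D$ to $D$ crosses one valve, and then the box through one of the slots. Its relative gain is at least
$$\log(mr)-\kappa(s)-\Lambda .$$
Here $\Lambda$ depends only on the body, on $\Omega$, $R$, $E$ and on the constant of Lemma \ref{splitter_lem}. It does not depend on $m$, on the feet or on the transports. Put $Q=e^{\Lambda+1}$. By Lemma \ref{return_lem} and Section \ref{end_ssec}, it only remains to find disjoint slots with
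\begin{equation}\label{size_eqn}
r\ge Qe^{\kappa(s)}/m .
\end{equation}

\emph{Choice of the slots ---} There is $c_0>0$ such that every open set $\Omega'\subset\Omega$ contains at least $c_0\vol(\Omega')r^{-n}$ disjoint cells of size $r$, for all small $r$. Indeed, given a maximal disjoint family of such cells, the corresponding translates of $\delta_r(\Delta\Delta^{-1})$ cover any prescribed compact subset of $\Omega'$ when $r$ is small.

Apply Lemma \ref{load_lem} with $\eps<c_0\vol(\Omega)/(12Q^n)$, and put $t_l=\rho_1+\dots+\rho_l$, $t_0=0$. Take an auxiliary two-colored cover of $\tau$, by intervals $J$. For each pair $(J,l)$ such that $Z_{J,l}={\rm supp}(\rho_l)\cap h_l^{-1}(J)$ is nonempty, put
$$a_{J,l}=\max_{Z_{J,l}}t_l-\min_{Z_{J,l}}t_{l-1},\qquad b_{J,l}=\max_{Z_{J,l}}e^{n\kappa_l}.$$
By uniform continuity, if the $J$ are small enough, then $\sum_la_{J,l}b_{J,l}\le2\eps$ for each $J$.

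Split $\Omega$ into two halves of equal volume, one for each color of $J$. For each $J$, choose in its half some disjoint open sets $\Omega_{J,l}$ of volumes $3Q^na_{J,l}b_{J,l}/c_0$. This is possible by the choice of $\eps$. Now take $m$ so large that, whenever $a_{J,l}>0$, the set $\Omega_{J,l}$ contains $2(a_{J,l}m^n+1)$ disjoint cells of size $Qb_{J,l}^{1/n}/m$.

Number the valves by $j=1,\dots,m^n$. Given $j$ and $s\in\tau$, there is an $l$ with
$$t_{l-1}(s)<j/m^n\le t_l(s),$$
and then a $J$ containing $h_l(s)$ in its interior. A small interval around $s$ lies in $Z_{J,l}$, and over it the $l$-th transport is realized in $Y$. Give this interval the label $(J,l)$. Refining, we get for the $j$-th valve a two-colored cover by labelled intervals.

A given label is used by at most $a_{J,l}m^n+1$ valves. So each pair (valve, color) using it can be given its own cell in $\Omega_{J,l}$. Use this cell, with the $l$-th transport, for all the intervals having that valve, color and label. Condition (\ref{size_eqn}) holds by the definition of $b_{J,l}$.

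Finally, suppose that two slots meet. Then they use the same half of $\Omega$ over the same point of $\tau$, hence the same $J$. So they have the same $l$, the same valve and the same color. But distinct intervals of one color are disjoint, and $h_l$ is injective. The slots are thus disjoint, and Proposition \ref{cap_pro} is proved. \qed

\section{Deforming foliations into contact structures}\label{deformation_sec}

Let $\alpha$ be a nonsingular $1$-form on $M$ defining $\F$, and write $d\alpha=\eta\wedge\alpha$. The restriction of $\eta$ to the leaves is closed; it is the \emph{holonomy form}. If the transversals are parametrized by $\alpha$, then every transport satisfies $\kappa=\log|h'|$. We say that $\F$ has \emph{expanding holonomy} if $\eta$ is expanding. Equivalently, every point is the origin of a path whose holonomy has derivative larger than $1$ at this point. In the terminology of \cite{DKN}, there are no non-expandable points. The condition is $C^1$-open.

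\begin{rmk}\label{example_rmk}
Consider a group of diffeomorphisms of the circle containing an irrational rotation and an element $g$ which is not a rotation. Its suspensions have expanding holonomy, since any point can be rotated into the set $\{g'>1\}$.

In particular, let $H$ be the $2n$-ball with two $1$-handles, and let $P=H\times\Sp^1$ carry the suspension of these two diffeomorphisms. This foliation is taut, and its leaves are parallelizable and meet $\partial P$. Theorem $B$ gives a form which is Liouville with respect to the holonomy form, and whose boundary is convex and overtwisted in every leaf. This answers Question 6.6 of \cite{BM} in the negative, for all $n\ge2$.
\end{rmk}

\begin{TC}
Let $\F=\ker\alpha$ be a taut foliation with expanding holonomy on a closed manifold $M$ of dimension $2n+1\ge5$. Let $\omega$ be a nondegenerate leafwise $2$-form.

Then there is a $1$-form $\lambda$ on $M$ such that $d_\eta\lambda$ is leafwise nondegenerate and homotopic to $\omega$. For all small $t>0$, the form $\alpha+t\lambda$ is contact, and lies in the almost contact class of $(\F,\omega)$.
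\end{TC}

\begin{proof}
We check hypothesis (2) of Theorem $A$, by the classical argument for hyperbolic holonomy. Let $\tau$ be a union of closed transversals meeting every leaf. By compactness there is $r>0$ with the following property: each $x\in\tau$ has a holonomy map $h_x$ whose inverse is defined on the closed $r$-neighborhood of $h_x(x)$, with derivative at most $1/2$.

Start from a point $x_0\in\tau$ in a minimal set, and put $x_{i+1}=h_{x_i}(x_i)$. Choose $i<j$ such that $x_i$ and $x_j$ are less than $r/2$ apart. The inverse of $h_{x_{j-1}}\circ\dots\circ h_{x_i}$ contracts the $r$-neighborhood of $x_j$ into itself. Its fixed point is the limit of the iterates of $x_j$, so lies in the minimal set. The corresponding loop has contracting linear holonomy, and is absorbing.

Theorem $A$ gives $\lambda$ along the leaves; extend it to $M$ in any way. On the kernel of $\alpha+t\lambda$ one has $\alpha=-t\lambda$, hence
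$$d(\alpha+t\lambda)=t\,(d\lambda-\eta\wedge\lambda).$$
This kernel tends to $T\F$ as $t\to0$, and the last assertion follows (compare \cite{BM}, Lemma 6.1).
\end{proof}

\begin{cor}
On a closed connected manifold of dimension at least $5$, every almost contact structure is homotopic to an exact conformal symplectic foliation whose leaves are dense, and which deforms linearly to contact structures.
\end{cor}

\begin{proof}
We use the relative form of Meigniez's theorem \cite{Me}. On a compact connected manifold of dimension at least $4$, take a cooriented codimension-$1$ Haefliger structure and a hyperplane field which, near the boundary, come from one foliation transverse to the boundary. Then they are homotopic, relative to the boundary, to a foliation with dense leaves.

After a homotopy, the given hyperplane field is tangent to the slices of an embedded $\Sp^1\times\D^{2n}$. Embed there the manifold $P=H\times\Sp^1$ of Remark \ref{example_rmk}. Homotope the field so that it is tangent to the suspension on $P$; this is possible because both fields are transverse to the circles. The Haefliger structure of $P$ extends to $M$, because $P$ has the homotopy type of a $2$-complex and the classifying space of smooth cooriented codimension-$1$ Haefliger structures is $2$-connected \cite{Ma,Th}.

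Apply Meigniez's theorem to $M\setminus\Int P$. The resulting foliation of $M$ has dense leaves, so is taut. Every leaf meets $P$, so the holonomy is expanding. Apply Theorem $C$.
\end{proof}

Call $\F$ \emph{holonomous}, as in \cite{BM}, if every minimal set contains a loop with nontrivial linear holonomy. In view of dimension $3$ and of Theorem $C$ of \cite{BM}, one could hope that this suffices in Theorem $C$. It does not.

\begin{TD}
There is a closed $5$-manifold with a taut, holonomous, leafwise almost complex foliation, for whose holonomy form $\eta$ no form $d_\eta\lambda$ is leafwise nondegenerate.
\end{TD}

The proof uses the work of Kronheimer and Mrowka, on which nothing else in this paper depends. A symplectic $4$-manifold $(L,\varpi)$ with a compatible metric is \emph{asymptotically flat almost K\"ahler} (\cite{KM}, Condition 3.1) if there is a proper function $\sigma>0$ such that:
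\begin{itemize}
\item $e^{-\eps\sigma}$ is integrable for every $\eps>0$;
\item after division by $\sigma(x)^2$, the metric and $\varpi$ have bounded geometry on a ball of fixed radius around $x$, uniformly in $x$.
\end{itemize}
Let $\mathfrak s_\varpi$ be the canonical spin$^c$ structure. The structures $\mathfrak s_\varpi+a$, for $a\in H^2_c(L;\Z)$, then have Seiberg-Witten invariants, which compactly supported diffeomorphisms preserve up to sign. One has
\begin{equation}\label{km_eqn}
SW(\mathfrak s_\varpi)=\pm1,\qquad SW(\mathfrak s_\varpi+a)=0\ \text{ if }a\ne0\text{ and }[\varpi]\cup a\le0 .
\end{equation}
Theorem 1.1 of \cite{KM} states this for the completion of a filling. We use it for asymptotically flat almost K\"ahler manifolds, which are the setting of the analysis in Sections 3 and 4 of that paper.

\begin{proof}[Proof of Theorem $D$]
Let $V$ be a Hopf surface blown up at a point, so that $\pi_1V=\Z$. Suspend over $V$ an orientation-preserving diffeomorphism $g$ of the circle with exactly two fixed points, both hyperbolic. The foliation is taut and leafwise almost complex. Its minimal sets are two compact leaves with linear holonomy.

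Let $L$ be a noncompact leaf; it is the universal cover of $V$. On $L$ one has $\eta=dF$. On the $k$-th fundamental domain, $F$ equals $\log(g^k)'(x)$ up to a bounded term, for some point $x$ not fixed by $g$. So $F$ tends to $-\infty$ linearly at \emph{both} ends.

Assume that $d_\eta\lambda$ is nondegenerate, and choose a compatible leafwise metric on the closed manifold. Multiply the form and the metric by $e^{-F}$ on $L$. We get the exact symplectic form $\varpi=d(e^{-F}\lambda)$, with a compatible metric. All the derivatives of $F$ are bounded in the original metric. Hence the two conditions above hold with $\sigma=e^{-F/2}$.

The leaf $L$ contains an embedded sphere of self-intersection $\pm1$. Complex conjugation near this sphere yields a compactly supported diffeomorphism which reverses its homology class. The class $c_1(\mathfrak s_\varpi)$ is odd on the sphere, so this diffeomorphism takes $\mathfrak s_\varpi$ to $\mathfrak s_\varpi+a$ with $a\neq0$. Thus $SW(\mathfrak s_\varpi+a)=\pm1$. But $[\varpi]\cup a=0$, since $\varpi$ is exact. This contradicts (\ref{km_eqn}).
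\end{proof}

The following points remain open.

\begin{qst}
Does Theorem $A$ (1) hold for $n=2$? Is there an example as in Theorem $D$ in dimension at least $7$? Can tautness be dropped from Theorem $C$?
\end{qst}

\end{document}
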